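\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\sF}{\mathsf F}
\newcommand{\sS}{\mathsf S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fB}{\mathfrak B}
\newcommand{\hG}{\widehat G}
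\numberwithin{equation}{section}

\begin{document}
\title{Plancherel Measures and Local Langlands in Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We describe the ring of functions on the stack of Langlands parameters of an arbitrary quasi-split $p$-adic group, integrally at every prime $\ell\neq p$. It has a filtration whose graded pieces are finite and in perfect duality for an explicit measure. We deduce that the local Langlands correspondence in families follows, for all groups and all $\ell\neq p$, from three standard conjectures on complex representations. Conversely, it implies the formal degree conjecture for generic representations with elliptic parameter, up to $\ell$-adic units.
\end{abstract}
\maketitle

\section{Introduction}
The local Langlands correspondence is expected to respect congruences modulo primes $\ell$ different from the residue characteristic $p$. For $\GL_n$ this is a theorem of Helm and Moss \cite{HM}, whose proof rests on $\gamma$-factors in families and a converse theorem. With classical groups in view, Girsch \cite{Gir} developed the twisted doubling method in families, and Girsch and Kurinczuk \cite{GK} have since studied Langlands--Shahidi factors and local transfer in families. For a general reductive group no converse theorem is available.

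The general statement was formulated by Dat, Helm, Kurinczuk and Moss \cite{DHKMb}. Let $G$ be a quasi-split group over a $p$-adic field and let $\Lambda=\overline{\mathbb Z}_\ell$. Let $R_G$ be the ring of functions on the stack of Langlands parameters over $\Lambda$, and let $E_G$ be the endomorphism ring of a Gelfand--Graev representation over $\Lambda$. Their conjecture, \emph{local Langlands in families}, says that the correspondence induces a map from $R_G$ to the integral Bernstein centre, and that the resulting map $R_G\to E_G$ is an isomorphism. They derive this from properties of the complex correspondence when $\ell$ is banal, in a suitable sense. At the other primes different Bernstein components become congruent, and neither ring need be normal. Fargues and Scholze \cite{FS} construct a canonical candidate $\FS\colon R_G\to E_G$.

In this article we treat all primes and all quasi-split groups, with no tameness assumption. The converse theorem is replaced by a duality on the Galois side.

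Our first result describes $R_G$. Along the unramified twists of a parameter, an element of $R_G$ is a Laurent polynomial, and the size of its exponents defines a filtration. For a dominant rational cocharacter $\lambda$ of $\hG$, fixed by the Galois group, let $M_\lambda$ be the corresponding Levi subgroup. Let $R_{M_\lambda}^{\pm\lambda}\subseteq R_{M_\lambda}$ consist of the functions whose only exponent is $\pm\lambda$. To an inertial class $c$ of parameters we attach the number
$$m(c)=\frac{\pm1}{a_c\,|\mathcal G_c(\mathbb F_q)|_{p'}}.$$
Here $\mathcal G_c$ is the finite reductive group defined by the action of Frobenius on the connected centralizer of inertia, and $a_c$ is the number of Frobenius-stable components of the full centralizer. See Section \ref{secpar} for details.

\begin{mainthm}[Theorem \ref{structure}]
For every $G$ and every $\ell\neq p$, the graded module associated to $R_G$ is $\bigoplus_\lambda R_{M_\lambda}^\lambda$. The pairing
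$$R_{M_\lambda}^\lambda\times R_{M_\lambda}^{-\lambda}\to\Lambda,\qquad (a,b)\mapsto\sum_c m(c)\,(ab)(c)$$
takes values in $\Lambda$ and is perfect on each connected component.
\end{mainthm}

Next consider three statements about complex representations and their Fargues--Scholze parameters. We impose them on every Levi subgroup of $G$, including $G$.
\begin{itemize}
\item[(H1)] Every semisimple parameter belongs to exactly one generic irreducible representation.
\item[(H2)] Generic supercuspidal representations satisfy the formal degree conjecture of Hiraga--Ichino--Ikeda \cite{HII}.
\item[(H3)] The local coefficients of Shahidi \cite{Sha} attached to generic supercuspidal representations are given by Artin $\gamma$-factors.
\end{itemize}
Genericity refers to a fixed Whittaker datum. Section \ref{secmass} states the weaker forms of (H2) and (H3) that we use.

\begin{mainthm}[Theorem \ref{llif}]
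If {\rm(H1)--(H3)} hold, then $\FS\colon R_G\to E_G$ is an isomorphism.
\end{mainthm}

Thus the conjecture of \cite{DHKMb}, for the Fargues--Scholze correspondence, is a consequence of standard conjectures in characteristic zero. This theorem is conditional. The hypotheses are open for general groups, and we do not prove them; see \cite{CF,DvHKZ} for recent progress on the complex correspondence. As an illustration we check them from the literature for $\GSp_4$ (Corollary \ref{gsp4}).

The role of formal degrees is not an artefact of the method. Write $d(\pi)$ for the formal degree of $\pi$, and $d(\varphi)$ for the value predicted in \cite{HII} for a generic representation with parameter $\varphi$. The next result uses none of the hypotheses.

\begin{mainthm}[Theorem \ref{formal}]
Let $\varphi$ be an elliptic semisimple parameter of $G$. The sum of the formal degrees of the generic representations of a given depth with parameter $\varphi$ lies in $d(\varphi)\Lambda$. If $\FS\colon R_G\to E_G$ is an isomorphism, then $d(\pi)/d(\varphi)\in\Lambda^\times$ for the generic representation $\pi$ with parameter $\varphi$.
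\end{mainthm}

We sketch the proofs. To realize a given leading term in $R_G$, we take the trace of Frobenius on the cohomology of the derived fixed locus of inertia in a flag variety. This trace is integral by construction, and the Lefschetz formula evaluates it as a sum of Hall--Littlewood type. The functions with exponent zero are controlled by a finite complete intersection, whose Jacobian is the prime-to-$p$ order of a finite reductive group. Integration against the Plancherel measure is an integral functional on $E_G$, and (H2) and (H3) identify it with the above pairing up to units. By duality the leading term of any element of $E_G$ comes from $R_G$, and we conclude by induction.

Several ideas come from earlier work. Symmetrizing forms were used to compare Gelfand--Graev algebras of finite groups with rings on the dual side by Bonnaf\'e--Kessar \cite{BK} and Li--Shotton \cite{LS}. Our Lefschetz formula is modelled on Macdonald's formula \cite{Mac}. A filtration of a similar kind appears in the work of Li--Nadler--Yun \cite{LNY} on the commuting stack. The appendix adapts arguments of Steinberg \cite{St65}; twisted conjugation is studied in detail by Xiao--Zhu \cite{XZ}.

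\section{Notation and Conventions}
Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$, and let $W_F\supset I_F\supset P_F$ be its Weil, inertia and wild inertia groups. Choose a lift $\Fr$ of arithmetic Frobenius and a generator $s$ of tame inertia. They generate a subgroup $\cW\subset W_F/P_F$ with the relation $\Fr\,s\,\Fr^{-1}=s^q$.

Fix $\ell\ne p$ and put $\Lambda=\overline{\mathbb Z}_\ell$ and $K=\overline{\mathbb Q}_\ell$. We fix an isomorphism $K\cong\mathbb C$, and hence a square root of $p$. We write $a\sim b$ if $a/b\in\Lambda^\times$. All schemes of finite type below descend to the integers of a finite extension of $\mathbb Q_\ell$, so results for noetherian schemes apply to them.

Throughout, $G$ is a quasi-split connected reductive $F$-group, or its group of $F$-points, with a Whittaker datum $(U,\psi)$. Levi subgroups are standard and carry the restricted datum. Parabolic induction and Jacquet functors are normalized. Haar measures are chosen so that open pro-$p$ subgroups have volume a power of $\sqrt p$; the measures of \cite{HII} are of this kind. For a Levi subgroup $M$, let $\widehat A_M$ be the identity component of $Z(\widehat M)^{W_F}$. It acts on representations and on parameters of $M$ by unramified twisting.

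\section{Background in Representation Theory}
\subsection{Gelfand--Graev Representations}
Put $W_G=\cInd_U^G\psi$, with coefficients in $\Lambda$, and $E_G=\End_G(W_G)$. An irreducible representation over $K$ is \emph{generic} if it receives a nonzero map from $W_G$. We use the following facts.
\begin{enumerate}
\item The summand of $W_G$ of any given depth is finitely generated and projective \cite[\S5]{DHKMb}.
\item After inverting $\ell$, its endomorphism ring is the ring of regular functions on the generic Bernstein components of that depth \cite{BH}. The points of these components correspond to the generic irreducible representations.
\item The Jacquet module of $W_G$ along the opposite of a standard parabolic subgroup with Levi $M$ is $W_M$ \cite[Theorem 2.2]{BH}. The proof only involves integration over unipotent groups and is valid over $\Lambda$. This gives a map $E_G\to E_M$, which on functions is pullback along parabolic induction.
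\item Decomposing elements of $W_M$ according to their support shows that the homogeneous components of an element of $E_M$ under unramified twisting lie in $E_M$.
\end{enumerate}

\begin{lemma}\label{trace}
Let $W'$ be a finitely generated summand of $W_G$ cut out by a central idempotent, and let $E'=\End_G(W')$. For $u\in E'\otimes K$, let $\theta(u)$ be the integral of $u$ against the Plancherel measure over the generic tempered representations. Then $\theta(E')\subseteq\Lambda$. If $\theta(uE')\subseteq\Lambda$, then $u\in E'$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the Hecke algebra of $G$ over $\Lambda$. Write $W'=\mathcal H^Ne$ with an idempotent $e\in M_N(\mathcal H)$, so that $E'=eM_N(\mathcal H)e$. On an irreducible representation $\pi$ the rank of $e$ is $\dim\Hom(W',\pi)\le 1$. The Plancherel formula therefore gives $\theta(u)=\tr u(1)$, which proves the first claim. For $a\in M_N(\mathcal H)$ we have $\theta(u\cdot eae)=\tr(ua)(1)$. Every value of every entry of $u$ is of this form, which proves the second.
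\end{proof}

For a generic Bernstein component $\fs$ with idempotent $1_\fs$, we call $\mu(\fs)=\theta(1_\fs)$ its \emph{mass}.

\subsection{The Fargues--Scholze Map}
Let $Z_G$ be the scheme of $1$-cocycles of $W_F$ in $\hG$ over $\Lambda$, as in \cite{DHKMa,FS}, and put $R_G=\cO(Z_G)^{\hG}$.

\begin{proposition}\label{fsmap}
The Fargues--Scholze correspondence is induced by a homomorphism from $R_G$ to the Bernstein centre of $G$ over $\Lambda$. These homomorphisms are compatible with parabolic induction and unramified twisting.
\end{proposition}
\begin{proof}
Over $K$, and over $\Lambda$ when the centre of $G$ is connected, this is contained in \cite[Theorems I.9.6 and VIII.3.6]{FS}. In general, embed $G$ in a group $G'$ with connected centre and the same derived group. An element $r\in R_G$ defines a central distribution on $G$ with values in $K$. By \cite[Theorem IX.6.1]{FS}, its extension by zero to $G'$ is the distribution attached to the pullback of $r$ to $Z_{G'}$. Hence it is integral.
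\end{proof}

We write $\FS\colon R_G\to E_G$ for the resulting map.

\section{Families of Langlands Parameters}\label{secpar}
A \emph{tame datum} is a split connected reductive group $H$ over $\Lambda$ with an action of a finite quotient of $\cW$ that preserves a Borel pair. We write $T$ for the torus of this pair. The image of $s$ in the quotient has order prime to $p$. Inside the semidirect product we put
$$Z_H=\{(\sF,\sS)\in H\Fr\times Hs\mid \sF\sS\sF^{-1}=\sS^q\},\qquad R_H=\cO(Z_H)^H.$$
All notions in this section apply to tame data as well as to $\hG$.

We recall some results of \cite{DHKMa}. The scheme $Z_G$ is flat and reduced, and its connected components are affine of finite type. \emph{From now on, functions are assumed to be supported on finitely many connected components.} The $K$-points of $R_G$ are the conjugacy classes of semisimple parameters. The connected components of the variety they form are normal, and we call them \emph{inertial classes}. By \cite[\S3]{DHKMa}, the stack $[Z_G/\hG]$ is a disjoint union of stacks
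\begin{equation}\label{pieces}
[Z_C/C^+].
\end{equation}
Here $C$ is a tame datum, namely the connected centralizer of the image of $P_F$ under a parameter, and $C^+$ is a union of components of the full centralizer. By Lemma \ref{conn}, the quotient $C^+/C$ is a $p$-group.

\subsection{The Measure}
For a semisimple parameter $\varphi$, let $C_\varphi$ be the centralizer of $\varphi(I_F)$. The inertial class $c$ of $\varphi$ consists of the conjugates of the semisimple parameters that agree with $\varphi$ on $I_F$ and send $\Fr$ into $C_\varphi^\circ\varphi(\Fr)$. Let $\mathcal C_\varphi\subseteq C_\varphi$ be the stabiliser of this coset, and put $a_c=[\mathcal C_\varphi:C_\varphi^\circ]$.

Let $d_i$ be the degrees of the basic invariant polynomials on $\Lie C_\varphi^\circ$, and let $\varepsilon_i$ be the corresponding eigenvalues of $\varphi(\Fr)$. In each degree the $\varepsilon_i$ are stable under inversion. We set
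$$J_c=\prod_i(1-\varepsilon_iq^{d_i}),\qquad m(c)=\frac1{a_cJ_c}.$$
Then $|J_c|=|\mathcal G_c(\mathbb F_q)|_{p'}$, where $\mathcal G_c$ is the reductive group over $\mathbb F_q$ defined by the based root datum of $C_\varphi^\circ$ with its Frobenius action.

\subsection{Exponents}
Fix a rational inner product on the cocharacters of a maximal torus of $\hG$, invariant under the Weyl group and the Galois group. It gives a conjugation invariant norm on all rational cocharacters.

Let $\varphi$ be semisimple and let $A$ be a maximal torus of its centralizer. By \cite[\S7]{St68}, the centralizer of $A$ in $C_\varphi^\circ$ is a maximal torus, contained in a Borel subgroup normalized by $\varphi(\Fr)$. For $t\in A$, let $t\varphi$ be the parameter obtained by replacing $\varphi(\Fr)$ with $t\varphi(\Fr)$. Up to conjugacy, these exhaust the inertial class of $\varphi$. For $u\in R_G\otimes K$ write
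$$u(t\varphi)=\sum_{\nu\in X^*(A)}u_\nu(\varphi)\,\nu(t).$$
The $\nu$ with $u_\nu(\varphi)\neq0$ are the \emph{exponents} of $u$. We view them as rational cocharacters of $A$ by means of the inner product. Let $\|u\|$ be the largest norm of an exponent, as $\varphi$ varies. On finitely many connected components these norms lie in a discrete set.

A \emph{dominant} $\lambda$ will mean a dominant rational cocharacter fixed by the Galois action. Every exponent is conjugate to one. Let $M=M_\lambda$ be the Levi subgroup whose dual is the centralizer of $\lambda$. Let $R_M^{\pm\lambda}$ be the set of elements of $R_M$ having no exponent other than $\pm\lambda$. Thus $R_G^0$ consists of the functions that are constant on every inertial class.

If $\|u\|\le|\lambda|$, let $u^\lambda$ be the component of $u|_{Z_M}$ of weight $\lambda$ for $\widehat A_M$. An exponent of $u^\lambda$ has orthogonal projection $\lambda$ on $\widehat A_M$ and has norm at most $|\lambda|$, so it equals $\lambda$. Hence $u^\lambda\in R_M^\lambda\otimes K$, and $u^\lambda$ is integral if $u$ is.

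\section{Structure of the Ring $R_G$}
\begin{theorem}\label{structure}
\begin{enumerate}
\item For $\rho\geq0$, the map $u\mapsto(u^\lambda)_\lambda$ sends $\{u\in R_G\mid\|u\|\le\rho\}$ onto $\bigoplus R_{M_\lambda}^\lambda$, where $\lambda$ runs over the dominant elements of norm $\rho$. Its kernel consists of the $u$ with no exponent of norm $\rho$.
\item Let $M=M_\lambda$. On each connected component of $Z_M$ the modules $R_M^{\lambda}$ and $R_M^{-\lambda}$ are finite and free. The formula $\langle a,b\rangle=\sum_cm(c)(ab)(c)$, summed over the inertial classes of $M$, defines a perfect $\Lambda$-valued pairing between them.
\end{enumerate}
\end{theorem}

We deduce this from three propositions, which are proved at the end of the section. Call a tame datum $H$ \emph{special} if $X^*(T)$ has a $\cW$-stable basis consisting of a basis of $X^*(H)$ and of weights $\omega_\alpha$ dual to the simple coroots. The derived group of $H$ is then simply connected, and the Levi subgroups $M_\lambda$ of $H$ are again special. We write $\fc_H=Hs/\!/H$.

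\begin{proposition}\label{reduction}
It is enough to prove Theorem \ref{structure} for special tame data.
\end{proposition}

\begin{proposition}\label{duality}
Let $H$ be special. Then $R_H^0$ is the image of $\cO(\fc_H)$. It is finite and free over $\Lambda$, and $\langle\,,\rangle$ is a perfect pairing on it.
\end{proposition}

\begin{proposition}\label{transfer}
Let $H$ be special, $\lambda$ dominant and $M=M_\lambda$. Suppose that $R_M^\lambda$ or $R_M^{-\lambda}$ is nonzero. Then $R_M^\lambda$ contains a unit $z$ of $R_M$. For every $h\in\cO(\fc_M)$ there is $r\in R_H$ with $\|r\|\le|\lambda|$ and $r^\lambda=zh$, all of whose exponents of norm $|\lambda|$ are conjugate to $\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{structure}]
The description of the kernel follows from the definitions. For the rest we may work with a special datum. Either both modules $R_M^{\pm\lambda}$ vanish, or $R_M^{\pm\lambda}=z^{\pm1}R_M^0$. So (2) follows from Proposition \ref{duality} for $M$. That proposition also shows that every element of $R_M^\lambda$ has the form $zh$, so (1) follows from Proposition \ref{transfer}.
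\end{proof}

\subsection{Proofs of auxiliary results}
\begin{proof}[Proof of Proposition \ref{duality}]
Let $\chi\colon Hs\to\fc=\fc_H$ be the quotient map. By Lemma \ref{quot}, $\fc$ is a product of affine lines and multiplicative groups. Let $n$ be its relative dimension. The map $\sS\mapsto\Fr^{-1}\sS^q\Fr$ induces an endomorphism $\vartheta$ of $\fc$. Let $\fB$ be its scheme of fixed points. Then $(\sF,\sS)\mapsto\chi(\sS)$ maps $Z_H$ to $\fB$.

Let $\sS$ be a geometric point of $Hs$ above $\fB$. By Lemma \ref{regular}, its semisimple part is conjugate to its own $q^k$-th power, for some $k\geq1$ independent of $\sS$. So that part has bounded finite order, prime to $p$. Hence $\fB$ is quasi-finite and its $K$-points are integral. As it is cut out by $n$ equations, $\fB$ is a finite flat complete intersection over $\Lambda$.

A point $b\in\fB(K)$ corresponds to a semisimple class of elements $\sS$. The $\sF$ with $(\sF,\sS)\in Z_H$ form a coset of the centralizer $H^\sS$, which is connected by Lemma \ref{conn}. So $\fB(K)$ is the set of inertial classes, and $a_b=1$. By Luna's slice theorem, $x\mapsto\chi(\exp(x)\sS)$ identifies the formal neighbourhood of $0$ in $\Lie H^\sS/\!/H^\sS$ with that of $b$ in $\fc$. In these coordinates $\vartheta$ is induced by $x\mapsto q\,\mathrm{Ad}(\sF)^{-1}x$. Therefore
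$$\det(1-d\vartheta_b)=J_b\neq0,$$
and $\fB_K$ is reduced.

We now apply Tate's theorem on finite flat complete intersections \cite[Appendix]{MR}. It says that $\Hom_\Lambda(\cO(\fB),\Lambda)$ is free of rank one over $\cO(\fB)$, with a generator whose product with the Jacobian is the trace. This generator is $u\mapsto\sum_bu(b)/J_b$. So $\langle\,,\rangle$ is perfect on $\cO(\fB)$.

It remains to show that the inclusions $\cO(\fB)\subseteq R_H^0\subseteq\cO(\fB)\otimes K$ give $R_H^0=\cO(\fB)$. It suffices to find an open subscheme of $Z_H$ that is faithfully flat over $\fB$. Let $\mathcal U\subseteq Hs$ be as in Lemma \ref{regular}, and let $\sS$ be a geometric point of $\mathcal U_\fB=\mathcal U\times_\fc\fB$. Its semisimple part has order prime to $p$, so $\sS$ and $\sS^q$ generate the same closed subgroup and have the same centralizer. Thus $\Fr^{-1}\sS^q\Fr$ lies in $\mathcal U$. It follows that the locus $\sS\in\mathcal U$ in $Z_H$ is the base change of
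$$H\times\mathcal U\to\mathcal U\times_\fc\mathcal U$$
along the map $\mathcal U_\fB\to\mathcal U\times_\fc\mathcal U$, $\sS\mapsto(\sS,\Fr^{-1}\sS^q\Fr)$. It is therefore faithfully flat over $\mathcal U_\fB$, and hence over $\fB$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Let $\Xi$ be the group of $\Fr$-invariants in the coinvariants $X^*(M)_s$. Since $X^*(M)$ is a permutation module, averaging embeds $\Xi$ as a lattice in $X^*(M)_{\mathbb Q}^{\cW}$. We regard $\lambda$ as an element of this space. In Steps 1--3 we assume that $\lambda\in\Xi$.

\emph{Step 1: construction.} Choose $\eta,\nu\in X^*(M)$ such that $\eta$ lifts $\lambda$ and $\Fr\,\eta-\eta=s\nu-\nu$. Let $P$ be the parabolic subgroup with Levi $M$ whose unipotent radical has roots pairing negatively with $\lambda$. Put $Y=H/P$, and let $L_\eta$ be the $H$-equivariant line bundle on $Y$ with fibre $\eta$ at the base point $y_0$. An element of $H\gamma$, for $\gamma\in\cW$, acts on $Y$ and carries $L_\eta$ to $L_{\gamma\eta}$.

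The scheme $X_\gamma=\{(\sS,y)\in H\gamma\times Y\mid \sS y=y\}$ is smooth over $\Lambda$ and projective over $H\gamma$. So the derived direct image $\mathcal K_\gamma(\eta)$ of $L_\eta$ is a perfect complex on $H\gamma$. On $Z_H$ we have morphisms of derived pullbacks
\begin{equation}\label{endo}
\sS^*\mathcal K_s(\eta)\xrightarrow{\ \sF\ }(\sS^q)^*\mathcal K_{s^q}(\Fr\,\eta)\longrightarrow \sS^*\mathcal K_s(\Fr\,\eta)\xrightarrow{\ \sim\ }\sS^*\mathcal K_s(\eta)\xrightarrow{\ h\ }\sS^*\mathcal K_s(\eta).
\end{equation}
The first is the action of $\sF$. The second is the base change morphism for $X_s\to X_{s^q}$, $(\sS,y)\mapsto(\sS^q,y)$. For the third, note that on $X_s$ the action of $\sS$ identifies $L_\nu$ with $L_{s\nu}$, and hence $L_{\Fr\,\eta}$ with $L_\eta$. In the fourth we view $h$ as a function on $X_s=H\times^PPs$.

Let $r\in\cO(Z_H)$ be the trace of the composite. The construction is $H$-equivariant, so $r\in R_H$. Applied to $M$ in place of $H$, with $h=1$, it produces a unit $z\in R_M$. If $g\in M$ commutes with $\sS$, then
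\begin{equation}\label{zchar}
z(g\sF,\sS)=\eta(g)\,z(\sF,\sS).
\end{equation}
In particular $z\in R_M^\lambda$.

\emph{Step 2: values.} Let $\varphi=(\sF,\sS)$ be a semisimple $K$-point. Then $\sS$ has finite order prime to $p$, and $Y^\sS=Y^{\sS^q}$ is smooth. The scheme $X_s$ is the preimage of the diagonal under the smooth map $(\sS,y)\mapsto(\sS y,y)$. So the derived fibre of $X_s$ at $\sS$ is the derived intersection of the graph of $\sS$ with the diagonal.

In formal coordinates $x_i$ on which $\sS$ acts linearly, this intersection is given by the Koszul complex of the functions $(\sS-1)x_i$. Its cohomology sheaf in degree $-j$ is $\Omega^j_{Y^\sS}$. Since $\sS^q-1=(1+\sS+\dots+\sS^{q-1})(\sS-1)$, the second map in \eqref{endo} acts on this sheaf by $q^j$. Thus $r(\varphi)$ is the sum over $j$ of $(-q)^j$ times the trace of the induced map on $R\Gamma(Y^\sS,\Omega^j\otimes L_\eta)$.

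Suppose that the fixed points of $\sF$ on $Y^\sS$ are isolated. The Lefschetz formula for coherent cohomology \cite[III, 6.12]{SGA5} then gives
\begin{equation}\label{lefschetz}
r(\varphi)=\sum_{y}(zh)(\varphi_y)\,\frac{\det(1-q\sF\mid T_y^*Y^\sS)}{\det(1-\sF\mid T_y^*Y^\sS)}.
\end{equation}
Here $y=gP$ runs over the fixed points of $\varphi$, and $\varphi_y$ is the projection of $g^{-1}\varphi g$ to $Z_M$.

\emph{Step 3: exponents.} Let $A$ be a maximal torus of the centralizer of $\varphi$. The variety $Y^\sS$ is a finite union of flag varieties of $H^\sS$, and the centralizer of $A$ in $H^\sS$ is a torus. So $A$ has finitely many fixed points on $Y^\sS$, with nonzero weights on their cotangent spaces. Hence \eqref{lefschetz} applies to $t\varphi$ for very general $t\in A$, and gives an identity of rational functions
$$r(t\varphi)=\sum_y(zh)(\varphi_y)\,\lambda_y(t)\,\rho_y(t).$$
Here $y$ runs over the common fixed points of $\varphi$ and $A$, and $\rho_y$ is the quotient of determinants. If we write $y=gP$ with $A\subseteq gTg^{-1}$, then $\lambda_y$ is the orthogonal projection of $g\lambda g^{-1}$ to $A$.

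Along a generic cocharacter of $A$, each $\rho_y$ has a finite limit. So the exponents of $r$ at $\varphi$ lie in the convex hull of the $\lambda_y$. They have norm at most $|\lambda|$, with equality only for conjugates of $\lambda$.

Suppose now that $\varphi\in Z_M$, and choose $A$ so that it contains $\lambda$. Then $\lambda_y=\lambda$ only for $y=y_0$. The weights on $T^*_{y_0}Y$ pair negatively with $\lambda$, so $\rho_{y_0}$ tends to $1$ along generic directions close to $\lambda$. The coefficient of $\lambda$ is therefore $(zh)(\varphi)$. This proves that $r^\lambda=zh$.

\emph{Step 4: $\lambda$ lies in $\Xi$.} Let $u\ne0$ have $\pm\lambda$ as its only exponent. Choose $N\geq1$ with $N\lambda\in\Xi$. Step 1 gives a unit $z'\in R_M^{\pm N\lambda}$, and $u^N/z'$ lies in $R_M^0$. Choose a semisimple point $(\sF,\sS)$ at which $u\neq0$.

By \eqref{zchar}, the function $g\mapsto u(g\sF,\sS)/u(\sF,\sS)$ on the connected group $M^\sS$ has a character of $M$ as its $N$-th power. So it is itself a character of $M^\sS$, and it is trivial on the connected group $M_{\rm der}^\sS$. By Lemma \ref{conn} it descends to $(M/M_{\rm der})^s$, whose character group is $X^*(M)_s$. Its $N$-th power is $\pm N\lambda$, so $\lambda\in\Xi$.
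\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
We first pass from $\hG$ to a tame datum. Consider a piece $[Z_C/C^+]$ as in \eqref{pieces} and put $\Pi=C^+/C$. The corresponding factor of $R_G$ is $R_C^\Pi$. Exponents can be computed in $C$, since they only depend on connected centralizers.

The scheme $Z_{M_\lambda}$ is the fixed locus of $\lambda$ in $Z_G$. So the union of the stacks $[Z_{M_\lambda}/\widehat M_\lambda]$ classifies parameters together with a rational cocharacter of their centralizer (cf.\ \cite[\S1.4]{HL}). Over our piece, it is therefore the quotient by $\Pi$ of the analogous stack for $C$. It follows that the modules in the theorem for $G$ are the $\Pi$-invariants of those for $C$. As $|\Pi|$ is invertible in $\Lambda$, surjectivity and perfectness pass to invariants.

We must compare the measures. An inertial class $c$ for $G$ is a $\Pi$-orbit of classes $c'$ for $C$, with $J_{c'}=J_c$. The stabiliser of $c'$ in $\Pi$ is the image of $\mathcal C_\varphi$, which has order $a_c/a_{c'}$. Hence $\sum_{c'}m(c')=|\Pi|\,m(c)$. The same argument applies to pairs $(\varphi,\lambda)$.

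Next we pass from $C$ to a special datum. By Lemma \ref{cover} there is a central extension $1\to D\to H\to C\to1$ with $D$ a torus and $H$ special. Extend the inner product invariantly to $H$. Let $D_s$ be the torus of coinvariants.

Changing a lift of a point of $Z_C$ changes the defect in the relation $\sF\sS\sF^{-1}=\sS^q$ by a homomorphism $D^2\to D$. Its cokernel is that of the isogeny $\Fr-q$ of $D_s$, so it is surjective. Hence $Z_H\to Z_C$ is a torsor under the diagonalizable group $\mathbb D=Z^1(\cW,D)$. The same holds for Levi subgroups. Exponents of $\mathbb D$-invariant functions are orthogonal to $D$, so the modules in the theorem for $C$ are the $\mathbb D$-invariants of those for $H$. Taking $\mathbb D$-invariants is exact, and the pairing is $\mathbb D$-invariant. So surjectivity and perfectness are again preserved.

It remains to compare the measures for $H$ and $C$; the argument for their Levi subgroups is the same. The group $\mathbb D(K)$ acts on the inertial classes $b$ of $H$ through its quotient $\mathbb D_0=\ker(\Fr-q\mid D_s)$. The orbits are the inertial classes $c$ of $C$. We have $J_b=\delta J_c$, where $\delta=\det(1-q\Fr\mid\Lie D^s)=\pm|\mathbb D_0|$.

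Let $(\sF,\sS)$ represent $b$. If $g\in C$ centralizes the image of $\sS$, then a lift of $g$ conjugates $\sS$ to $d_g\sS$ for some $d_g\in D$. Since $H^\sS$ is connected, $g\mapsto d_g$ identifies the component group of the centralizer in $C$ with the stabiliser of $b$ in $D_s$. Replacing $\sS$ by $\sS^q$ changes no centralizer and replaces $d_g$ by $d_g^q$. So the $q$-th power map is injective on this stabiliser, and $d_{\sF g\sF^{-1}}^q=\Fr(d_g)$. The Frobenius-stable components thus correspond to the stabiliser of $b$ in $\mathbb D_0$, which therefore has order $a_c$. We obtain
$$\sum_{b\mapsto c}m(b)=\frac{|\mathbb D_0|}{a_c\,\delta J_c}=\pm m(c),$$
with a sign independent of $c$.
\end{proof}

\section{Plancherel Masses}\label{secmass}
In this section we compare $\mu(\fs)$ with $m(c)$. We use the following observation.

\begin{lemma}\label{charzero}
Assume {\rm(H1)}. Then $\FS$ matches the generic Bernstein components with the inertial classes, and is an isomorphism on each of them. The supercuspidal components correspond to the elliptic classes.
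\end{lemma}
\begin{proof}
An inertial class $c$ consists of the unramified twists of an elliptic parameter of some Levi subgroup $L$. This parameter comes from a generic representation $\sigma$ of $L$. By compatibility with parabolic induction, $\sigma$ is supercuspidal, and the Bernstein component $[L,\sigma]$ maps onto $c$. By (H1) this map is bijective and no other component maps to $c$. Since $c$ is normal, the map is an isomorphism.
\end{proof}

\subsection{Supercuspidal Components}
Let $A_G$ be the maximal split central torus of $G$, of dimension $k$. Let $\hG^\natural$ be the kernel of the map from $\hG$ to the dual torus of $A_G$. For an elliptic semisimple parameter $\varphi$, let $S_\varphi^\natural$ be its centralizer in $\hG^\natural$, and put
$$d(\varphi)=\frac{|\gamma(0,\varphi,\Lie\hG^\natural)|}{|S_\varphi^\natural|}.$$
The form of (H2) that we use is that $d(\sigma)\sim d(\varphi_\sigma)$ for generic supercuspidal $\sigma$.

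Let $n(\sigma)$ be the number of unramified twists of $\sigma$ having the same restriction to $A_G$ as $\sigma$. Let $n(\varphi)$ be the number of unramified twists of $\varphi$ having the same image in the dual torus of $A_G$ as $\varphi$.

\begin{proposition}\label{cuspmass}
If $\sigma\in\fs$ is generic supercuspidal and $\varphi\in c$ is elliptic, then
$$\mu(\fs)\sim\frac{n(\sigma)\,d(\sigma)}{(q-1)^k},\qquad m(c)\sim\frac{n(\varphi)\,d(\varphi)}{(q-1)^k}.$$
In particular, {\rm(H1)} and {\rm(H2)} imply $\mu(\fs)\sim m(c)$ when $\fs$ corresponds to $c$.
\end{proposition}
\begin{proof}
The first formula is the Plancherel formula, since the maximal compact subgroup of $A_G$ has volume $\sim(q-1)^k$.

For the second, note that $T_\varphi=C_\varphi^\circ$ is a torus. Put $T^\natural=T_\varphi\cap\hG^\natural$ and $\mathcal C^\natural=\mathcal C_\varphi\cap\hG^\natural$. The parameters counted by $n(\varphi)$ are the orbits of $\mathcal C^\natural$ on $T^\natural\varphi(\Fr)$, and each has a stabiliser of order $|S_\varphi^\natural|$. The identity component of $T^\natural$ acts transitively on each component of this coset, with stabiliser of order $|\det(1-\Fr\mid\Lie T^\natural)|$. Moreover $[\mathcal C^\natural:T^\natural]=a_c$, because $\hG=\widehat A_G\hG^\natural$. Hence
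$$\frac{n(\varphi)}{|S_\varphi^\natural|}=\frac1{a_c\,|\det(1-\Fr\mid\Lie T^\natural)|}.$$
On the other hand, the absolute value of the $\epsilon$-factor is a power of $\sqrt p$, so
$$|\gamma(0,\varphi,\Lie\hG^\natural)|\sim\frac{\det(1-\Fr\mid\Lie T^\natural)}{\det(1-q^{-1}\Fr\mid\Lie T^\natural)}.$$
The denominator is $\sim J_c/(q-1)^k$, which gives the formula. Finally, (H1) and compatibility with twisting give $n(\sigma)=n(\varphi)$.
\end{proof}

\subsection{General Components}
Let $P=LN$ be a standard parabolic subgroup, and let $\sigma$ be a generic unitary supercuspidal representation of $L$. As $\chi$ runs over the unramified characters of $L$, the spaces $\Hom(W_G,i_P(\sigma\chi))$ form a trivial line bundle. Choose a generator $v_P$, and similarly $v_{\overline P}$. The standard intertwining operators satisfy
$$J_{\overline P|P}\,v_P=c_P\,v_{\overline P},\qquad J_{P|\overline P}\,v_{\overline P}=c_{\overline P}\,v_P,$$
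for rational functions $c_P$ and $c_{\overline P}$ of $\chi$. Up to monomials these are inverses of local coefficients. Their product is Harish-Chandra's function $j$.

Let $\fn$ and $\overline\fn$ be the nilradicals of the two opposite parabolic subgroups of $\hG$ attached to $P$. Letting $W_F$ act through the parameter of $\sigma\chi$, we put
$$\Delta(\chi)=\frac{\det(1-q\Fr\mid\fn^{I_F})}{\det(1-\Fr\mid\fn^{I_F})},\qquad \overline\Delta(\chi)=\frac{\det(1-q\Fr\mid\overline\fn^{I_F})}{\det(1-\Fr\mid\overline\fn^{I_F})}.$$
Up to monomials these are inverses of Artin $\gamma$-factors at $0$. The form of (H3) that we use is:
\begin{equation}\label{h3}
c_P/\Delta\text{ is a monomial, and }j/(\Delta\overline\Delta)\text{ is a constant in }\Lambda^\times.
\end{equation}
Which nilradical is called $\fn$ depends on conventions and plays no role below.

\begin{proposition}\label{mass}
Assume {\rm(H1)--(H3)}. If the generic Bernstein component $\fs$ corresponds to the inertial class $c$, then $\mu(\fs)\sim m(c)$.
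\end{proposition}
\begin{proof}
Write $\fs=[L,\sigma]$. Let $\fs_L$ be the orbit of $\sigma$ under unramified twisting, so that $\fs=\fs_L/W_\fs$ for a finite group $W_\fs$. By Lemma \ref{charzero} we may identify $\fs_L\to\fs$ with a map of inertial classes $c_L\to c$. We work over $\mathbb C$.

\emph{Step 1.} We claim that the function $\kappa=\sum_{w\in W_\fs}w\overline\Delta$ is the constant $\pm m(c_L)/m(c)$.

Let $\varphi$ be a general point of $c_L$. Then $T_\varphi=C_\varphi^\circ\cap\widehat L$ is a maximal torus of $C_\varphi^\circ$, and $\overline\fn^{I_F}$ is the nilradical of a Frobenius-stable Borel subgroup containing it. Let $\mathcal N\subseteq\mathcal C_\varphi$ be the normalizer of the coset $T_\varphi\varphi(\Fr)$. The fibre of $c_L\to c$ through $\varphi$ is a free orbit of $\mathcal N/(\mathcal N\cap\widehat L)$.

The group $\mathcal N$ meets every component of $\mathcal C_\varphi$, since any element can be corrected by $C_\varphi^\circ$ so as to preserve our Borel pair. Also $[\mathcal N\cap\widehat L:T_\varphi]=a_{c_L}$, and $(\mathcal N\cap C_\varphi^\circ)/T_\varphi$ permutes the Frobenius-stable Borel subgroups containing $T_\varphi$ simply transitively. So $\kappa(\varphi)$ is $a_c/a_{c_L}$ times the sum of $\det(1-q\Fr)/\det(1-\Fr)$ over the nilradicals of these Borel subgroups.

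Let $\mathcal B$ be the flag variety of $C_\varphi^\circ$. By the Lefschetz formula for the sheaves $\Omega^i_{\mathcal B}$, the last sum equals $\sum_iq^i\tr(\Fr\mid H^{2i}(\mathcal B))$. This is the number of rational Borel subgroups of $\mathcal G_c$, which is $|J_c/J_{c_L}|$. The claim follows.

\emph{Step 2.} We use a theorem of Heiermann \cite[\S2]{Hei}. It states that for a polynomial family of finite rank operators $\xi(\chi)\colon i_P(\sigma\chi)\to i_{\overline P}(\sigma\chi)$, the function
$$g\mapsto\int_{\rm far}\tr\bigl(J_{\overline P|P}^{-1}\,\xi(\chi)\,i_P(\sigma\chi)(g^{-1})\bigr)\,d\chi$$
has compact support. The integral is taken, for the probability measure, over a translate of the unitary characters that lies deep in the chamber of $P$.

Write the $\fs$-component of $W_G\otimes\mathbb C$ as $\mathcal H^Ne$, as in Lemma \ref{trace}, but with complex coefficients. On $i_P(\sigma\chi)^N$ the idempotent $e$ is a projector $e(\chi)$ onto the line of $v_P$. By \eqref{h3}, the entries of $J_{\overline P|P}\,e(\chi)/\Delta(\chi)$ are polynomial. Applying Heiermann's theorem to them produces an element $u\in eM_N(\mathcal H)e=\cO(\fs)$ such that
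\begin{equation}\label{far}
\theta(uu')=\int_{\rm far}u'\,\Delta^{-1}\,d\chi\qquad\text{for all }u'\in\cO(\fs).
\end{equation}

Restrict to those $u'$ that are divisible by the numerator of $\Delta$ and vanish on all tempered representations in $\fs$ induced from discrete series of Levi subgroups larger than $L$. They form a nonzero ideal. For such $u'$ we can move the contour in \eqref{far} to the unitary characters. On the other hand, the Plancherel formula \cite[VIII.1.1]{Wal} gives
$$\theta(uu')=\frac{\beta\,\mu(\fs_L)}{|W_\fs|}\int_{\rm unitary}uu'\,j^{-1}\,d\chi,$$
where $\beta$ is a power of $\sqrt p$ that depends on the Haar measures. Comparing the two expressions yields
$$\beta\,\mu(\fs_L)\,u=\sum_{w\in W_\fs}w(j/\Delta).$$
By \eqref{h3} and Step 1, $u$ is a constant with $u\sim\kappa/\mu(\fs_L)$.

Now take $u'=1$ in \eqref{far}. The integral is the limit of $\Delta^{-1}$ deep in the chamber, which is a power of $q$. So $u\,\mu(\fs)\sim1$. By Proposition \ref{cuspmass} we conclude that
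$$\mu(\fs)\sim\mu(\fs_L)/\kappa\sim m(c_L)/\kappa=\pm m(c).\qedhere$$
\end{proof}

\section{Local Langlands in Families}
\begin{theorem}\label{llif}
Suppose that {\rm(H1)--(H3)} hold for all Levi subgroups of $G$. Then $\FS$ is an isomorphism from the ring of all functions on $[Z_G/\hG]$ onto $E_G$.
\end{theorem}
\begin{proof}
Each connected component of $Z_G$ contains finitely many inertial classes. By Lemma \ref{charzero}, it cuts out a finitely generated summand of $W_G$, and $W_G$ is the sum of these. So it is enough to treat elements of finite support. For every Levi subgroup $M$, the same lemma gives inclusions
$$R_M\subseteq E_M\subseteq R_M\otimes K,$$
compatible with restriction to smaller Levi subgroups and with twisting. We identify generic Bernstein components with inertial classes, and put $f(c)=\mu(c)/m(c)$.

For $b\in R_M^0$, Lemma \ref{trace} shows that $\langle f,b\rangle=\theta(b)$ lies in $\Lambda$. By Theorem \ref{structure}(2), the restriction of $f$ to any connected component of $Z_M$ lies in $R_M^0$. By Proposition \ref{mass} all its values are units. As $R_M^0$ is finite over $\Lambda$ on each component, multiplication by $f$ is an automorphism of $R_M^0$.

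Let $u\in E_G$. We show that $u\in R_G$ by induction on $\rho=\|u\|$. Let $\lambda$ be dominant of norm $\rho$ and put $M=M_\lambda$. By facts (3) and (4) of Section 3.1, $u^\lambda$ lies in $E_M$. For $b\in R_M^{-\lambda}$, the product $u^\lambda f^{-1}b$ is an element of $E_M$ that is constant on inertial classes. Hence
$$\langle u^\lambda,b\rangle=\sum_c\mu(c)\,(u^\lambda f^{-1}b)(c)=\theta(u^\lambda f^{-1}b)\in\Lambda.$$
By Theorem \ref{structure}(2), $u^\lambda\in R_M^\lambda$.

By Theorem \ref{structure}(1) there is $r\in R_G$ with $\|r\|\le\rho$ and $r^\lambda=u^\lambda$ for all dominant $\lambda$ of norm $\rho$. We may take $r$ to be supported on the same connected components as $u$. Then $u-r\in E_G$ is zero or has smaller norm. As the norms lie in a discrete set, this completes the induction.
\end{proof}

For the next theorem we drop the hypotheses (H1)--(H3).

\begin{theorem}\label{formal}
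\begin{enumerate}
\item Fix a depth. For an inertial class $c$, let $f(c)=m(c)^{-1}\sum\mu(\fs)$, summed over the generic Bernstein components of that depth that map to $c$. Then $f\in R_G^0$. In particular, if $\varphi$ is elliptic, then $\sum d(\pi)\in d(\varphi)\Lambda$, where $\pi$ runs over the generic representations of that depth with parameter $\varphi$.
\item If $\FS\colon R_G\to E_G$ is an isomorphism and $\pi$ is generic with elliptic parameter $\varphi$, then $d(\pi)\sim d(\varphi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
ad (1): Apply Lemma \ref{trace} to the summand of $W_G$ of the given depth. For $b\in R_G^0$ we get $\langle f,b\rangle=\theta(\FS(b))\in\Lambda$, so $f\in R_G^0$ by Theorem \ref{structure}(2).

Now let $\varphi\in c$ be elliptic. A component $\fs$ mapping to $c$ is supercuspidal. If $\sigma\in\fs$, then $\fs$ contains exactly $n(\sigma)/n(\varphi)$ representations with parameter $\varphi$. So Proposition \ref{cuspmass} shows that $\sum d(\pi)$ is a unit multiple of $f(c)\,d(\varphi)$.

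ad (2): Let $\fs$ be the unique component above $c$, and identify $E_G$ with $R_G$. By (1) it is enough to show that $m(c)/\mu(\fs)\in\Lambda$.

For $u\in E_G$, let $u_0\in E_G$ be its component of weight zero for $\widehat A_G$. Then $u_0$ is constant on $c$, and $\theta(1_\fs u)=\mu(\fs)\,u_0(c)$. By Theorem \ref{structure}(2) the function $1_\fs/m(c)$ lies in $R_G^0$. Hence so does its product with $u_0$, and pairing that product with $1$ gives $u_0(c)\in\Lambda$.

Lemma \ref{trace} now shows that $1_\fs/\mu(\fs)$ lies in $E_G$, and therefore in $R_G^0$. Pairing it with $1$ gives $m(c)/\mu(\fs)\in\Lambda$.
\end{proof}

\begin{remark}
On a connected component of $Z_G$ the ring $R_G^0$ is local. So the function $f$ of Theorem \ref{formal} is constant there modulo the maximal ideal of $\Lambda$. If $f(c)$ is a unit for one inertial class, then every inertial class in that component contains the parameter of a generic representation. Likewise, the proof of Theorem \ref{llif} only needs $\mu(c)\sim m(c)$ for one class in each connected component of each $Z_M$.
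\end{remark}

\begin{corollary}\label{gsp4}
For $G=\GSp_4$, the map $\FS\colon R_G\to E_G$ is an isomorphism for every $p$ and every $\ell\neq p$.
\end{corollary}
\begin{proof}
The proper Levi subgroups are products of copies of $\GL_1$ and $\GL_2$. For these and for $G$, the Fargues--Scholze correspondence is the semisimplification of the classical one \cite[Theorem I.9.6]{FS}, \cite[Theorem II]{DvHKZ}.

By \cite{GT}, a packet contains a generic member exactly when its adjoint $L$-function is regular at $1$, and that member is unique. Each semisimple parameter underlies exactly one such $L$-parameter, namely the one with maximal monodromy \cite{DHKMb}. This gives (H1). Hypothesis (H2) is proved in \cite{GI,HII}. The factors that occur in (H3) are those of characters and of the standard and symmetric square representations of $\GL_2$, for which it follows from \cite{Sha,Hen}.
\end{proof}

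\appendix
\section{Results on Twisted Conjugation}
We collect here the facts on tame data that were used above.

\begin{lemma}\label{cover}
Every tame datum $C$ is the quotient of a special tame datum $H$ by a $\cW$-stable central torus.
\end{lemma}
\begin{proof}
Let $X$ be the character lattice of the maximal torus of $C$, and let $X_{\rm sc}$ be the weight lattice of its root system. Choose an equivariant embedding of $X$ into a permutation lattice $X'$ with torsion-free cokernel, for instance the coinduced lattice. Embed $X$ diagonally in $X_{\rm sc}\oplus X'$. Take the images of the roots as roots, and let the coroots act through $X_{\rm sc}$. This root datum defines a central extension $H$ of $C$ by a torus. Both pinned and inner automorphisms lift to $H$, so the action of $\cW$ lifts, and $H$ is special.
\end{proof}

\begin{lemma}\label{conn}
\begin{enumerate}
\item If a finite $p$-group acts on a connected reductive group over $K$, then the component group of the fixed subgroup is a $p$-group.
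\item Let $H$ be special, let $\gamma\in\cW$, and let $\sS\in H\gamma$ be a semisimple geometric point. Then $H_{\rm der}^\sS$ and $H^\sS$ are connected, and $H^\sS\to(H/H_{\rm der})^\gamma$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
ad (1): For a group of order $p$ this follows from \cite[\S\S8--9]{St68}. The general case follows by induction, using a normal subgroup of index $p$.

ad (2): The group $H_{\rm der}^\sS$ is connected by \cite[Theorem 8.1]{St68}. The group $(H/H_{\rm der})^\gamma$ is a torus, because $X^*(H)$ is a permutation module. The image of $H^\sS$ in it contains the image of $Z(H)^\gamma$, which has finite index. So the map is surjective and $H^\sS$ is connected.
\end{proof}

Now let $H$ be special. Choose $\sigma\in H(\Lambda)s$ acting on $H$ by a pinned automorphism, and let $n$ be the number of $\sigma$-orbits on the given basis of $X^*(T)$. For an orbit $O$, let $\omega_O$ be the sum of its elements. Let $V_O$ be the Weyl module of highest weight $\omega_O$. It carries an operator $\sigma$ that fixes the highest weight vector. Put $\chi_O(g\sigma)=\tr(g\sigma\mid V_O)$.

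\begin{lemma}\label{quot}
The ring $\cO(\fc_H)$ is the polynomial ring in the $\chi_O$, with those for $O\subset X^*(H)$ inverted. The quotient map $\chi\colon Hs\to\fc_H$ has a section.
\end{lemma}
\begin{proof}
Let $W$ be the Weyl group. The conjugates of $T\sigma$ are dense in the generic fibre, so restriction embeds $\cO(\fc_H)$ in $\Lambda[X^*(T)^\sigma]^{W^\sigma}$. The restriction of $\chi_O$ is the orbit sum of $\omega_O$ plus lower terms. This proves the first claim.

For each orbit $O$ of fundamental weights, choose a corresponding simple root $\alpha_O$. Let $x_O$ be its root homomorphism and let $n_O$ lift its reflection. For each orbit in $X^*(H)$, choose one cocharacter from the dual basis, and let $T_0$ be the torus these generate. Consider the elements
$$t\prod_Ox_O(c_O)\,n_O\cdot\sigma,\qquad t\in T_0.$$
The functions $\chi_O$ with $O\subset X^*(H)$ are coordinates on $T_0$.

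The element $x_O(c)n_O$ changes a weight by a multiple of $\alpha_O$. So a weight $\nu$ of $V_{O'}$ contributes to the trace only if $\nu-\sigma\nu=\sum_Ok_O\alpha_O$. In $\nu-\sigma\nu$, the coefficients of the simple roots sum to zero over each orbit. Hence all $k_O$ vanish and $\sigma\nu=\nu$. Each factor must then preserve the weight $\nu$. This forces $\nu$ to be dominant, and its contribution is a multiple of $\nu(t)\prod_Oc_O^{\langle\nu,\alpha_O^\vee\rangle}$.

The highest weight contributes $\pm c_{O'}$. The other weights only involve those $c_O$ for which $\omega_O$ has smaller height than $\omega_{O'}$. So $\chi$ maps our family isomorphically onto $\fc_H$.
\end{proof}

\begin{lemma}\label{regular}
Geometric points of $Hs$ with the same image under $\chi$ have conjugate semisimple parts. Let $\mathcal U\subseteq Hs$ be the locus where the centralizer in $H$ has dimension $n$. Then $\mathcal U$ is open, the map $\mathcal U\to\fc_H$ is smooth and surjective, and the action map $H\times\mathcal U\to\mathcal U\times_{\fc_H}\mathcal U$ is faithfully flat.
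\end{lemma}
\begin{proof}
Every geometric point of $Hs$ normalizes a Borel subgroup \cite[Theorem 7.2]{St68}. So it is conjugate to some $tu\sigma$, with $t\in T$ and $u$ in the unipotent radical of the fixed Borel subgroup. This element has the same image under $\chi$ as $t\sigma$, and their semisimple parts are conjugate. By Lemma \ref{quot}, $\chi(t\sigma)$ determines $t\sigma$ up to conjugacy. This proves the first claim.

A geometric fibre of $\chi$ therefore consists of conjugates of elements $\sS_0v$. Here $\sS_0$ is a fixed semisimple element, and $v$ is a unipotent element in a fixed coset of the connected group $H^{\sS_0}$. The unipotent elements in such a coset form an irreducible variety with a dense class \cite[I.1, I.4]{Spa}. So the fibre has a dense orbit.

The smooth locus of $\chi$ is open and invariant, and it contains the section of Lemma \ref{quot}. Hence it contains each of these dense orbits, and they have codimension $n$. All other orbits are smaller. Thus $\mathcal U$ is the union of the dense orbits, it is open by semicontinuity, and it is smooth and surjective over $\fc_H$.

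Finally, the action map is a surjection of smooth $\Lambda$-schemes. All its fibres have dimension $n$, which is the difference of the relative dimensions. So it is flat.
\end{proof}

\end{document}
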